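# Accessible sites and subdiffusion in a three-dimensional log-correlated potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Brownian particle in $\mathbb R^3$ whose drift is $\gamma$ times the gradient of a log-correlated Gaussian field. Its long-time behaviour has so far been understood only at weak disorder. We prove that for every $\gamma>0$ there is an exponent $z(\gamma)>2$ such that, almost surely, the particle needs a time $R^{z+o(1)}$ to reach distance $R$. We show that the conductivity of the medium also has an exponent, and that the two are tied by an Einstein relation which changes form at $\gamma=\sqrt6$. The proof compares the medium with a tree carrying a branching potential, and counts the accessible sites of this tree.

## 1. Introduction

The environment is built from a white noise $W$ on $\mathbb R^3\times(0,\infty)$ and a smooth radial function $\kappa$, supported in the ball $\mathbb B(0,1/2)$, with $\int\kappa^2=1$. For $a\le b$, put
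$$\Phi_{a,b}(x):=\int_{2^a}^{2^b}\!\!\int_{\mathbb R^3}\kappa\Big(\frac{x-y}{s}\Big)s^{-2}\,W(dy,ds),\qquad \Phi_n:=\Phi_{0,n},\qquad h:=\lim_{n\to\infty}\big(\Phi_n-\Phi_n(0)\big).$$
We write $P$ and $E$ for the law of $W$ and its expectation. The field $h$ is smooth, and $E(h(x)-h(y))^2=2\log|x-y|+O(1)$ at large distances.

Given $h$ and $\gamma>0$, let $\mathbf P^h$ be the law of the diffusion
$$dX_t=\gamma\nabla h(X_t)\,dt+\sqrt2\,dB_t,\qquad X_0=0,$$
and let $\tau_R$ be its exit time from $\mathbb B(0,R)$. The measure $e^{\gamma h}dx$ is reversible. Its volume growth exponent is
$$\psi:=\begin{cases}3+\gamma^2/2&\text{if }\gamma\le\sqrt6,\\ \sqrt6\,\gamma&\text{if }\gamma\ge\sqrt6.\end{cases}$$

Bouchaud, Comtet, Georges and Le Doussal [4] predicted power-law subdiffusion for this model in every dimension $d$. In our normalization their exponent is $2+\gamma^2/d$. Castillo and Le Doussal [6] predicted that, in dimensions one and two, the exponent freezes at strong disorder.

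In the plane, Biskup, Ding and Goswami [3] computed the exponent of the mean exit time of a lattice version for every $\gamma$; see also [8, 13]. Their proof rests on planar duality and on the fact that crossing paths meet.

In dimension $d\ge3$, the closest result is due to Armstrong, Bou-Rabee and Kuusi [2]. For potentials with *small* fluctuations, they construct a scaling limit and bound the effective diffusivity between two negative powers of the scale. Their exponents agree with the prediction of [4] up to higher-order terms.

To our knowledge, neither the existence of a displacement exponent nor subdiffusivity was known in dimension three beyond weak disorder. We prove both for all $\gamma$.

**Theorem 1.1.** *For every $\gamma>0$ there is a constant $z$ such that, for almost every $h$ and $\mathbf P^h$-almost surely,*
$$\lim_{R\to\infty}\frac{\log\tau_R}{\log R}=\lim_{R\to\infty}\frac{\log\mathbf E^h\tau_R}{\log R}=z,\qquad \lim_{t\to\infty}\frac{\log\sup_{s\le t}|X_s|}{\log t}=\frac1z.\tag{1.1}$$
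*Moreover*
$$2<z\le\psi-1,\qquad\text{and}\qquad z\ge1+(\sqrt6-2)\gamma\ \text{ if }\gamma\ge\sqrt6.\tag{1.2}$$

The second result identifies $z$. Let $\mathcal C(R)$ be the infimum of $\int|\nabla f|^2e^{\gamma h}$ over Lipschitz functions equal to $1$ on $\mathbb B(0,R)$ and to $0$ outside $\mathbb B(0,2R)$. The homogenized conductivity of the first $n$ scales is
$$\bar a_n:=\inf_\varphi E\big[|e_1+\nabla\varphi(0)|^2e^{\gamma\Phi_n(0)}\big],$$
where $\varphi$ runs over bounded, locally Lipschitz, stationary functionals of $W$.

**Theorem 1.2.** *For every $\gamma>0$ there is a constant $\zeta$ such that*
$$\mathcal C(2^n)=2^{(\zeta+o(1))n}\quad P\text{-a.s.},\tag{1.3}$$
$$\bar a_n=2^{(\zeta-1+o(1))n},\tag{1.4}$$
$$1\le\zeta<1+\gamma^2/2,\qquad\text{and}\qquad\zeta\le2\gamma-1\ \text{ if }\gamma\ge2.\tag{1.5}$$
*The exponent of Theorem 1.1 is $z=\psi-\zeta$.*

By (1.2), $z$ grows linearly in $\gamma$, so the value $2+\gamma^2/3$ cannot persist at strong disorder. By (1.4), the effective diffusivity $\bar D_n=\bar a_n/Ee^{\gamma\Phi_n(0)}$ has exponent $\zeta-1-\gamma^2/2$. Hence $4^n/\bar D_n$ has the same exponent as $\tau_{2^n}$ if and only if $\gamma\le\sqrt6$.

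We do not obtain a scaling limit or the value of $\zeta$. We also do not treat $d\ge4$: dimension three is essential in (3.3).

Our starting point is the idea of Andreoletti and Debs [1]. For a walk on a Galton–Watson tree, they reduce questions about visited sites to a count of *accessible* sites, those whose potential stays below a barrier along the whole ancestral line. They produce such sites by cutting the tree at regular generations.

Here the tree is that of dyadic cubes. Let $N=2^n$. A cube $Q$ of *level* $j\in\{0,\dots,n\}$ is a dyadic cube of side $2^j$. We denote its centre by $x_Q$ and its parent by $\hat Q$, and we set $Q^*:=\mathbb B(x_Q,100\cdot2^j)$. Two cubes are *neighbours* if their closures meet and their levels differ by at most one. Define the potential $V$ and the energies by
$$c(Q)=e^{-V(Q)}:=2^{\zeta j}e^{\gamma\Phi_{j,n}(x_Q)},\qquad\mathcal E_m(u;U):=\int_U|\nabla u|^2e^{\gamma\Phi_m},\qquad\mathcal E:=\mathcal E_n.$$
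We omit $U$ when it is $\mathbb R^3$. From now on $z$ denotes $\psi-\zeta$.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-p})$ for every $p$, uniformly in the cubes and points involved.

**Proposition 1.3.** *Let $\varepsilon>0$. W.o.p., a cube $Q$ carries a probability measure $\nu_Q$, with constant density on each unit cube, such that every cube $A\subset Q$ lying $k$ levels below $Q$ satisfies*
$$\nu_Q(A)\le N^\varepsilon\,2^{-zk}\,c(A)/c(Q).\tag{1.6}$$

The measure $\nu_Q$ is supported by accessible sites. On a tree, the series law then relates the potential to the walk. Its substitute in $\mathbb R^3$ is our main step.

**Proposition 1.4.** *Let $\varepsilon>0$. One can assign to every locally Lipschitz $u$ and every cube $Q$ a number $u_Q\in[\inf_Qu,\sup_Qu]$, equal to the mean of $u$ at level $0$, with the following property. If $Q,Q'$ are neighbours, then w.o.p., for all $u$,*
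$$|u_Q-u_{Q'}|^2\le N^\varepsilon\,\mathcal E(u;Q^*)/c(Q).\tag{1.7}$$

The proof joins small balls and fills the gaps at lower scales. This scheme comes from Bourdon and Kleiner [5], and a related one is used for random metrics in [7]. The difficulty specific to our setting is to pass a whole current through the gaps, rather than a single path, without a loss that accumulates over the scales. Lemma 3.2 is a rough relative of the blending in [9], and Lemma 4.1 uses hole-filling [15].

Section 2 deals with the environment and proves (1.3), (1.5) and Proposition 1.3. Section 3 proves Proposition 1.4 and (1.4). Section 4 proves (1.1). The appendices collect the facts (A1)–(A4) on the field and the classical results (B1)–(B5).

We write $Y\preceq Z$ if, for every $\varepsilon>0$, w.o.p. $Y\le N^\varepsilon Z$. When a function $u$ appears, the exceptional event does not depend on $u$. We freely intersect polynomially many (in $N$) such events. We set $r:=\lceil\log_2n\rceil$. By (A2), changing a level $j$ by $O(r)$, or moving a point by $n^C2^j$, changes $c(\cdot)$ and $e^{\gamma\Phi_{j,n}}$ only by a factor $N^{o(1)}$.

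## 2. Conductance and accessible sites

Let $\mathrm{Cap}_j(x)$ be the minimum of $\mathcal E_j(f)$ over functions equal to $1$ on $\mathbb B(x,2^j)$ and to $0$ outside $\mathbb B(x,2^{j+1})$. Put $\mathrm{Cap}_j:=\mathrm{Cap}_j(0)$ and $a_j:=E\,\mathrm{Cap}_j$.

For a cube $Q$ of level $j$, let $\chi_Q$ be the minimizer with $x=x_Q$. It is Lipschitz, takes values in $[0,1]$, and equals $1$ on $Q$. A linear cutoff shows that each moment of $\mathrm{Cap}_j$ grows at most exponentially in $j$.

### 2.1 Existence of $\zeta$ (proof of (1.3))

For $|t|\le0.4N$, the square $[0.4N,2N]\times[-0.8N,0.8N]\times\{t\}$ has one side in $\mathbb B(0,N)$ and the opposite side at distance at least $2N$ from the origin. By (B3), isotropy and the symmetry $\Phi_n\to-\Phi_n$, its conductance is at least $1$ with probability at least $1/2$. Integrating in $t$ gives
$$a_n\ge0.4N.\tag{2.1}$$

**Lemma 2.1.** *The limit $\zeta:=\lim n^{-1}\log_2a_n$ exists, and $\mathcal E(\chi_Q)\preceq c(Q)$. For every $\varepsilon>0$ there is $c>0$ such that $P(\mathrm{Cap}_n\le N^{\zeta-\varepsilon})\le N^{-c}$ for large $n$.*

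**Proof.** *The limit.* Let $k\ge4$ and $L=2^m$. Let $f$ be the minimizer between the radii $2^{m+k}$ and $2^{m+k+1}$ for the weight $e^{\gamma\Phi_{m,m+k}}$.

For a cube $B$ of level $m$, put $b_B=1$ if the support of $\chi_B$ meets the inner ball, and $b_B=0$ if it leaves the outer ball. Otherwise let $b_B$ be the mean of $f$ on $B$. In all cases $b_B$ is the mean of $f$ on a cube of level $m$ within distance $CL$ of $B$. So if $B,B'$ are within distance $5L$, the ordinary Poincaré inequality gives
$$|b_B-b_{B'}|^2\le CL^{-1}\int_{\mathbb B(x_B,CL)}|\nabla f|^2.$$

The function $F=\sum b_B\chi_B/\sum\chi_B$ is admissible for $\mathrm{Cap}_{m+k}$. On $B$ it satisfies $|\nabla F|^2\le C\sum_{B'}|b_B-b_{B'}|^2|\nabla\chi_{B'}|^2$. Since $\Phi_m$ is independent of $\Phi_{m,m+k}$, scaling yields
$$a_{m+k}\le Ca_m\,E\big[e^{\gamma O_k}\mathrm{Cap}_k\big].$$
Here $O_k$ is the largest oscillation of $\Phi_k$ on a ball of radius $C$ meeting $\mathbb B(0,2^{k+1})$. By (A2) at scale $k$, Hölder's inequality and (2.1), the last expectation is at most $2^{o(k)}a_k$. The error does not depend on $m$, so Fekete's argument gives the limit.

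*Upper tail.* It suffices to prove $\mathrm{Cap}_j\preceq2^{\zeta j}$ for $j\le n$. If $j\le r$, this follows from (A2).

Otherwise put $L=2^{j-r}$, and consider the spheres of radii $2^j+10iL$ for $1\le i\le2^r/20$. Cover each by $Cn^2$ balls $\mathbb B(x,L)$ centred on it. By Markov's inequality, the sum of the corresponding $\mathrm{Cap}_{j-r}(x)$ exceeds $N^\varepsilon2^{\zeta j}$ with probability at most $N^{-\varepsilon/2}$. These events are independent for different spheres, so w.o.p. at least one of them does not occur.

For that sphere, take the maximum of the minimizers and of the indicator of the enclosed ball. This function is admissible for $\mathrm{Cap}_j$, and $e^{\gamma\Phi_{j-r,j}}\preceq1$.

*Lower tail.* The upper tail and the moment bound give
$$a_n/2\le N^{\zeta+\varepsilon}P(\mathrm{Cap}_n\ge a_n/2)+o(1)$$
for every $\varepsilon>0$. Hence this probability is $N^{-o(1)}$. A shift of $W$ of $L^2$-norm $t$ changes $\log\mathrm{Cap}_n$ by at most $\gamma t\sqrt n$. We conclude by (B1), with $t$ a small multiple of $\varepsilon\sqrt n$. ∎

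By (A2), almost surely $h-\Phi_n=o(n)$ on $\mathbb B(0,2N)$. So (1.3) follows from the Borel–Cantelli lemma.

### 2.2 Bounds for $\zeta$ (proof of (1.5) and (1.2))

The bound $\zeta\ge1$ follows from (2.1).

Let $\gamma\ge2$, and let $M_t$ be the integral of $e^{\gamma\Phi_n}$ over the sphere of radius $t$. Radial test functions give $\mathrm{Cap}_n\le(\int_N^{2N}dt/M_t)^{-1}$. By (A2) and (A4), with probability tending to one, $M_t\le N^{2\gamma+\varepsilon}$ for at least half of these radii. Lemma 2.1 then gives $\zeta\le2\gamma-1$.

For the strict inequality, put $\phi=\Phi_{-1,0}$ and $\xi=\nabla\phi/\sqrt{1+|\nabla\phi|^2}$. By stationarity, for every unit vector $v$,
$$E\big[e^{\gamma\phi}\,v\cdot D\xi\,v\big]=-\gamma E\big[e^{\gamma\phi}(v\cdot\nabla\phi)(v\cdot\xi)\big]<0.$$
By continuity, we can therefore choose $t\in(0,1/8)$, $b>0$ and an integer $T$ such that
$$E\big[e^{\gamma\phi(0)}|v+tD\xi(y)v|^2\big]\le(1-b)\,|v|^2\,Ee^{\gamma\phi(0)}\qquad(|y|\le2^{-T},\ v\in\mathbb R^3).\tag{2.2}$$

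Let $\xi_i$ be built in the same way from $\Phi_{iT-1,iT}(2^{iT}\cdot)$. Set
$$F_i(x)=x+t2^{iT}\xi_i(2^{-iT}x),\qquad F=F_l\circ\dots\circ F_1,\qquad l=\lfloor n/T\rfloor.$$
The point $F_{i-1}\circ\dots\circ F_1(x)$ depends only on lower scales and lies within $2^{(i-1)T}$ of $x$. We integrate out the scales from the largest to the smallest, using (2.2) at each multiple of $T$. This gives
$$E\big[e^{\gamma\Phi_n(x)}|DF(x)v|^2\big]\le(1-b)^lN^{\gamma^2/2}|v|^2.$$

Let $f$ be the linear cutoff between the radii $5N/4$ and $7N/4$. Since $|F(x)-x|\le N/4$, the function $f\circ F$ is admissible. Hence $a_n\le C(1-b)^lN^{1+\gamma^2/2}$.

This proves (1.5). The bounds (1.2) for $z=\psi-\zeta$ follow, since $1+(\sqrt6-2)\sqrt6>2$.

### 2.3 Accessible sites at regular cuts (proof of Proposition 1.3)

Choose $0<\alpha<\sqrt6$ and $0<\beta<3-\alpha^2/2$ such that $\beta+\gamma\alpha\ge\psi-\varepsilon/2$.

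Call a cube *even* if it is of the form $2^i(2p+[0,1)^3)$ with $p\in\mathbb Z^3$. Fix a large integer $T$. The *children* of an even cube of level $i$ are its even subcubes of level $i-T$ on which $\Phi_{i-T,i}\ge\alpha T\log2$.

Even cubes of level $i$ are at distance at least $2^i$ from each other. So by (A1) this rule defines a Galton–Watson process. The oscillation of $\Phi_T$ on a unit cube has Gaussian tails, uniformly in $T$. The mean number of children is therefore
$$8^{T-1}P\Big(\inf_{[0,1]^3}\Phi_T\ge\alpha T\log2\Big)=2^{(3-\alpha^2/2+o(1))T}>2^{\beta T}.$$
By (B2), with a probability $p_0>0$ the process carries a unit flow which is at most $C2^{-\beta Ti}$ at each vertex of generation $i$.

Let $Q$ have level $j$. If $j<r+T$, the uniform measure satisfies (1.6) by (A2).

Otherwise, choose a multiple $j'$ of $T$ in $(j-r-T,j-r]$. The even subcubes of $Q$ of level $j'$ start at least $n^3/8$ independent processes. W.o.p. one of them carries such a flow. Stopping the flow at level $0$ defines $\nu_Q$.

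If $A$ lies $k$ levels below $Q$ and $\nu_Q(A)>0$, then by (A2)
$$\nu_Q(A)\preceq2^{-\beta k},\qquad V(A)-V(Q)\le(\zeta-\gamma\alpha)k\log2+o(n).$$
Together these imply (1.6). ∎

Summing (1.6) over the cubes $A$ lying $k$ levels below $Q$ gives
$$\sum_Ac(A)\succeq2^{zk}c(Q).\tag{2.3}$$

## 3. From the tree to the medium

Fix $\delta\in(0,1)$ and put $K=\lfloor\delta n\rfloor$. We first show that two distant small balls can be joined, at a cost $2^{zk}$ near the two ends. We then choose the ends at random so that (2.3) cancels this cost.

### 3.1 Links between distant balls

Let $m\ge0$, $5r\le k\le K$ and $m+k\le n$. Put $L=2^m$ and $D=2^{m+k}$. For two points $x,y$ and $1\le i\le n$, set
$$O=\mathbb B(x,20|x-y|),\qquad R_i=(100+10i)L,\qquad S_i=\{R_i\le\mathrm{dist}(\cdot,\{x,y\})\le R_i+3L\}.$$

Fix $\varepsilon>0$. We call $(x,y)$ a *link* if, for some $i\le n$, every Lipschitz $F$ which is constant on $\mathbb B(x,R_i)$ and on $\mathbb B(y,R_i)$ satisfies
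$$|F(x)-F(y)|^2\le N^{2\varepsilon}2^{zk-\zeta m}\Big[\mathcal E_m(F;S_i)+N^{C_0\sqrt\delta}\,\mathcal E_m(F;O\setminus S_i)\Big].\tag{3.1}$$
This event depends only on the restriction of $\Phi_m$ to $O$.

**Lemma 3.1.** *There is $C_0=C_0(\gamma)$ such that, for large $n$, every pair with $D\le|x-y|\le20D$ is a link with probability at least $1-2^{-K}$.*

**Proof.** *Step 1: some pair conducts well.* Put $J=N^\varepsilon2^{zk-\zeta m}$ and $U_{xy}=\mathbb B(x,n^2L)\cup\mathbb B(y,n^2L)$. Let $G_{xy}$ be the event that
$$|F(x)-F(y)|^2\le J\big[\mathcal E_m(F;U_{xy})+64^K\mathcal E_m(F;O\setminus U_{xy})\big]\tag{3.2}$$
for all Lipschitz $F$ which are constant on $\mathbb B(x,L)$ and on $\mathbb B(y,L)$.

Let $\mathcal X$ be the set of centres of the cubes of level $m$ meeting $\{D\le|\cdot|\le5D/4\}$. Define $\mathcal Y$ likewise with $\{7D/4\le|\cdot|\le2D\}$. For $(x,y)\in\mathcal X\times\mathcal Y$ we have $D/4\le|x-y|\le4D$ and $O\supset\mathbb B(0,2D)$.

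Suppose that $G_{xy}$ fails for all these pairs. Choose functions $F_{xy}$ violating (3.2), normalized so that $|F_{xy}(x)-F_{xy}(y)|=1$.

Take a curve crossing the annulus $\{D\le|\cdot|\le2D\}$, and let $q=\lceil2^k/10\rceil$. The curve visits at least $q$ cubes of $\mathcal X$ and $q$ cubes of $\mathcal Y$; select $q$ of each. For each of the $q^2$ selected pairs, the integral of $|\nabla F_{xy}|$ along the curve is at least $1$.

A given point belongs to $U_{xy}$ for at most $Cn^6q$ selected pairs. By the Cauchy–Schwarz inequality, the average of $|\nabla F_{xy}|$ over the selected pairs is therefore at most $\rho$, where
$$\rho^2:=Cn^6q^{-3}\sum_{\mathcal X\times\mathcal Y}|\nabla F_{xy}|^2\mathbf 1_{U_{xy}}+2\sum_{\mathcal X\times\mathcal Y}|\nabla F_{xy}|^2\mathbf 1_{U_{xy}^c}.$$
The function $\rho$ does not depend on the curve, so (B4) applies to it.

Put $\omega=e^{\gamma\Phi_{m,m+k}}$, and let $\Sigma$ be the sum of $\omega(x_B)$ over the cubes $B$ of level $m$ meeting $\mathbb B(0,2D)$. We have $\omega\preceq\omega(x)+\omega(y)$ on $U_{xy}$, and $\omega\preceq\Sigma$ on $\mathbb B(0,2D)$. Since $\mathcal X$ and $\mathcal Y$ have at most $C8^k$ elements,
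$$\mathrm{Cap}_{m+k}\preceq\frac1J\Big[q^{-3}\sum_{\mathcal X\times\mathcal Y}\big(\omega(x)+\omega(y)\big)+64^{k-K}\Sigma\Big]\preceq\frac\Sigma J.\tag{3.3}$$
The factor $q^{-3}$ compensates exactly for the number of cubes. This is where we use dimension three.

By Lemma 2.1 and (A4), with probability tending to one,
$$\mathrm{Cap}_{m+k}\ge N^{-\varepsilon/4}2^{\zeta(m+k)}\qquad\text{and}\qquad\Sigma\le N^{\varepsilon/4}2^{\psi k}.$$
As $z=\psi-\zeta$, these bounds contradict (3.3). So with probability tending to one some $G_{xy}$ occurs. In particular there is a deterministic pair $(x_0,y_0)$ with $P(G_{x_0y_0})\ge c\,64^{-k}$.

*Step 2: any pair.* Let $D\le|x-y|\le20D$. Map $(x_0,y_0)$ to $(x,y)$ by a similarity. Its ratio $\lambda$ lies in $[1/4,80]$.

The image of $\Phi_m$ has the law of $\Phi_{\log_2\lambda,\,m+\log_2\lambda}$. By (A2), this field differs from $\Phi_m$ by $o(n)$ w.o.p. Hence (3.2) holds for $(x,y)$ with probability at least $c\,64^{-K}$, after multiplying the radii $L$ and $n^2L$ by $\lambda$, and $J$ by $N^{\varepsilon/2}$. Call this event $G$.

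*Step 3: high probability.* By (B1), with probability at least $1-2^{-K}$ we can write $W=W'+\theta$, where $W'\in G$ and $\|\theta\|_2^2\le CK$. The corresponding fields satisfy
$$|\Phi_m(\xi)-\Phi'_m(\xi)|\le\sqrt n\,\|\theta\|_{L^2(\mathbb B(\xi,L/2)\times[1,L])}.$$
This is at most $C\sqrt\delta\,n$ everywhere.

The $L/2$-neighbourhoods of $S_1,\dots,S_n$ are disjoint. So on one of the shells $S_i$ the difference is at most $C\sqrt n$. We have $R_i\ge\lambda L$ and $R_i+3L\le\lambda n^2L$. The inequality defining $G$ for $W'$ therefore implies (3.1) for $W$, with this $i$. ∎

### 3.2 A dominating function

**Lemma 3.2.** *Let $\mathcal B$ be a family of at most $N^C$ cubes of level $m$, and let $a\in\mathbb R$ and $\Lambda\ge1$. Suppose that the numbers $u_A$ are the means of $u$ at level $0$, and that $c(A)|u_A-u_{\hat A}|^2\le\Lambda\,\mathcal E(u;A^*)$ for all strict subcubes $A$ of the cubes of $\mathcal B$.*

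*Then there is a Lipschitz $f\ge0$, supported in $\bigcup_{B\in\mathcal B}\mathbb B(x_B,2^{m+1})$, such that $f\ge|u-a|$ on the cubes of $\mathcal B$ and*
$$\mathcal E(f)\preceq\sum_{B\in\mathcal B}\big(\Lambda\,\mathcal E(u;B^*)+c(B)|u_B-a|^2\big).$$

**Proof.** For a unit cube $A$, let $\theta_A$ be the linear cutoff between the radii $1$ and $2$ around $x_A$. Take
$$f=\sum_{B\in\mathcal B}\Big(|u_B-a|\chi_B+\sum_{A\subsetneq B}|u_A-u_{\hat A}|\chi_A+\sum_{A\subset B\text{ of level }0}|u-u_A|\theta_A\Big).$$
Telescoping along ancestral lines gives $f\ge|u-a|$ on the cubes of $\mathcal B$.

There are at most $n+1$ levels. At each level, the supports and the balls $A^*$ have bounded overlap. The energy bound now follows from $\mathcal E(\chi_A)\preceq c(A)$ and from the ordinary Poincaré inequality at unit scale. ∎

### 3.3 Proof of Proposition 1.4

*Definition of $u_Q$.* Let $Q$ have level $j$. If $j\le6r$, let $u_Q$ be the mean of $u$ on $Q$.

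Otherwise put $m=(j-K)_+$ and $k=j-r-m$, so that $5r\le k\le K$. Choose a subcube of $Q$ of level $j-r$ uniformly at random. Inside it, choose a cube $B$ of level $m$ with probability proportional to $c(B)$. Call $p_Q$ the law of $B$, and let $u_Q$ be the smallest median of $u_B$ under $p_Q$.

In all cases, $u_Q$ lies between the smallest and the largest mean of $u$ on a unit cube of $Q$.

We shall prove that, for neighbours,
$$|u_Q-u_{Q'}|^2\preceq\Lambda\,\mathcal E(u;Q^*)/c(Q),\qquad\Lambda:=N^{C_2\sqrt\delta},\tag{3.4}$$
where $C_2$ does not depend on $\delta$. Taking $\delta$ small then gives the proposition.

For levels at most $6r+1$, (3.4) follows from (A2) and the ordinary Poincaré inequality. We may thus suppose that $Q$ has level $j>6r$ and that $Q'$ has level $j$ or $j+1$. The reverse order follows, since $Q^*\subset Q'^*$ when the levels differ.

We assume (3.4) up to level $m+1$ and deduce it for $Q,Q'$. Each use of this step gains at least $K-1$ levels. It is therefore used a bounded number of times, which preserves $\preceq$.

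Keep the notation $L=2^m$ and $D=2^{m+k}=2^{j-r}$. Cubes of level $j-r$ will be called *cells*.

*Step 1: a random chain.* Sample $B\sim p_Q$ and $B'\sim p_{Q'}$ independently. With probability $1-o(1)$ we have $|x_B-x_{B'}|\ge8D$. In that case, cut the segment $[x_B,x_{B'}]$ into $l\le Cn$ equal pieces of length between $8D$ and $16D$.

Put $B_0=B$ and $B_l=B'$. For $0<i<l$, choose a cube $B_i$ of level $m$ in the cell containing the $i$-th division point, with probability proportional to $c(B_i)$. Consecutive centres are at distance between $D$ and $20D$.

The law of this chain depends only on the noise at scales larger than $L$. It is therefore independent of $\Phi_m$.

The chain visits a given cell $A$ with probability at most $C/n$. Indeed, $x_B$ is within $\sqrt nD$ of $A$ with probability $O(n^{-3/2})$. If it is not, then $x_{B'}$ has to lie in a cone of aperture $C/\sqrt n$.

*Step 2: the steps of the chain are links.* At most $Cn^3$ cells can be visited. Call such a cell $A$ *bad* in either of the following cases.

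1. $|\Phi_{m,m+k}|>C_1K$ somewhere in $\mathbb B(x_A,500D)$, with $C_1$ as in (A3).
2. With probability greater than $n^{-4}$, the chain makes a step from $A$ whose two centres do not form a link.

The first case has probability at most $2^{-K}$. Given the noise at scales larger than $L$, the second has probability at most $n^42^{-K}$, by Lemma 3.1 and Markov's inequality.

For cells more than $2000D$ apart, the events of the first kind are independent, and those of the second kind are conditionally independent. Hence
$$P(\text{more than }\sqrt n\text{ cells are bad})\le2\,(Cn^72^{-K})^{c\sqrt n}.$$
So w.o.p. the environment is such that, with probability $1-O(n^{-1/2})$, the chain avoids the bad cells and all its steps are links.

*Step 3: the cost of one step.* Take such a chain, and put
$$e(B):=\mathcal E\big(u;\mathbb B(x_B,n^2L)\big)/c(B).$$
Let $x,y$ be the centres of $B_i,B_{i+1}$, and let $t$ be the index of the shell in (3.1).

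Apply Lemma 3.2 to the cubes of level $m$ meeting $\mathbb B(x,R_t)$, with $a=u_{B_i}$. Each of these cubes is joined to $B_i$ by $O(n)$ neighbours. The induction hypothesis therefore gives a function $f\ge|u-a|$ on $\mathbb B(x,R_t)$, supported in $\mathbb B(x,R_t+3L)$, with
$$2^{-\zeta m}\mathcal E_m(f)\preceq\mathcal E(f)/c(B_i)\preceq\Lambda\,e(B_i).$$

Near $x$, replace $u$ by $u-\max(-f,\min(f,u-a))$. Make the corresponding change near $y$, and call the result $F$. Then:

- $F=u_{B_i}$ on $\mathbb B(x,R_t)$ and $F=u_{B_{i+1}}$ on $\mathbb B(y,R_t)$;
- $2^{-\zeta m}\mathcal E_m(F;S_t)\preceq\Lambda\,(e(B_i)+e(B_{i+1}))$;
- $|\nabla F|\le|\nabla u|$ outside $S_t$.

The cell of $B_i$ is not bad, so $2^{-\zeta m}\mathcal E_m(u;O)\preceq2^{CK}\mathcal E(u;Q^*)/c(Q)$. If $C_2$ is large enough, (3.1) yields
$$|u_{B_i}-u_{B_{i+1}}|^2\preceq N^{2\varepsilon}\Lambda\Big[2^{zk}\big(e(B_i)+e(B_{i+1})\big)+\frac{\mathcal E(u;Q^*)}{c(Q)}\Big].\tag{3.5}$$
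The factor $N^{C_0\sqrt\delta}$ of (3.1) multiplies only the energy of $u$, and not that of $f$. This is why the same $C_2$ serves at every stage of the induction.

*Step 4: averaging.* Let $B$ be chosen in a cell $A$ with probability proportional to $c(B)$. The balls $\mathbb B(x_B,n^2L)$ overlap at most $Cn^6$ times. By (2.3), the mean of $e(B)$ is at most
$$\frac{Cn^6\,\mathcal E(u;Q^*)}{\sum_{B\subset A}c(B)}\preceq2^{-zk}\,\frac{\mathcal E(u;Q^*)}{c(Q)}.$$
The same bound holds for $B'$. This cancels the factor $2^{zk}$ in (3.5).

Apply Markov's inequality to $\sum_ie(B_i)$, and add up the $l\le Cn$ steps. For large $n$, with $p_Q\otimes p_{Q'}$-probability greater than $3/4$,
$$|u_B-u_{B'}|^2\le N^{3\varepsilon}\Lambda\,\mathcal E(u;Q^*)/c(Q).$$
On the other hand, $u_Q$ and $u_{Q'}$ are medians of independent variables. So $|u_B-u_{B'}|\ge|u_Q-u_{Q'}|$ with probability at least $1/4$, and the two events intersect.

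Since $\varepsilon$ is arbitrary, (3.4) follows. None of the exceptional events depends on $u$. ∎

### 3.4 Proof of (1.4)

Put $u=\sum_Q(x_Q\cdot e_1)\chi_Q/\sum_Q\chi_Q$, where $Q$ runs over the cubes of level $n$. Then $u-x_1$ is bounded and $E\,\mathcal E(u;Q)\le CN^2a_n$. Averaging over translations of the grid makes $u-x_1$ stationary. By convexity, $\bar a_n\le Ca_n/N$.

Conversely, let $Q$ have level $n$ and let $Q'=Q+Ne_1$. Let $\Lambda'$ be the best constant that can replace $N^\varepsilon$ in (1.7). The ordinary Poincaré inequality gives $\Lambda'\le N^C\sup_{Q^*}e^{-\gamma\Phi_n}$. With Proposition 1.4, it follows that $E\Lambda'\le2N^\varepsilon$.

Let $u=x_1+\varphi$, with $\varphi$ bounded and stationary. The rule $u\mapsto u_Q$ commutes with the addition of constants, and with joint translations of $u$ and $W$ by $N\mathbb Z^3$. Hence $E(u_{Q'}-u_Q)=N$. By the Cauchy–Schwarz inequality,
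$$N^2\le CN^{\varepsilon-\zeta+3}\,E\big[|e_1+\nabla\varphi(0)|^2e^{\gamma\Phi_n(0)}\big].$$
This gives the matching lower bound. ∎

## 4. Exit times

Fix a small $\eta>0$, and use Propositions 1.3 and 1.4 with $\varepsilon=\eta/10$. Constants appearing in exponents do not depend on $\eta$.

Put $w=e^{\gamma(h+\Phi_n(0))}$, so that the generator of $X$ is $\mathcal L=w^{-1}\nabla\cdot(w\nabla)$. By (A2), we may and do define $\mathcal E$ with the weight $w$.

By the Borel–Cantelli lemma, for almost every $h$ and all large $n$, the preceding estimates hold for all cubes meeting $\mathbb B(0,10N)$. By (A3), we also have $N^{-C}\le w\le N^C$ on this ball. We fix such an $h$.

For a cube $B$, (1.6) and $z>0$ give
$$\sum_{A\subset B}\nu_B(A)^2/c(A)\le CN^{\eta/10}/c(B).$$
Write $u-u_B$ as a telescoping sum along ancestral lines, and apply (1.7), the Poincaré inequality on unit cubes and the Cauchy–Schwarz inequality. We obtain
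$$\Big(\int|u-u_B|\,d\nu_B\Big)^2\le N^{\eta/4}\,\mathcal E(u;B^*)/c(B).\tag{4.1}$$

### 4.1 Decay of subsolutions

**Lemma 4.1.** *Let $R=2^j$ with $\eta n\le j\le n$, let $m=j-\lfloor\eta n\rfloor$, and let $|x|\le N$ and $s\ge0$. Let $v\ge0$ be Lipschitz on $\mathbb B(x,R)$, with $\mathcal Lv\ge sv$ weakly in its interior. Put $H(U)=\int_U(|\nabla v|^2+sv^2)w$. Assume that*
$$c(B)v_B^2\le N^{\eta/2}H(B^*)\tag{4.2}$$
*for all cubes $B$ of level $m$ with $B^*\subset\mathbb B(x,R)$. Then*
$$H(\mathbb B(x,R/2))\le\exp(-N^{\eta/4})\,H(\mathbb B(x,R)).$$

**Proof.** Write $L=2^m$ and $H_t=H(\mathbb B(x,t))$. Let $R/2\le t\le R-101L$. Apply Lemma 3.2, with $a=0$, to the cubes of level $m$ meeting the sphere $\partial\mathbb B(x,t)$. We get a function $f$ which dominates $v$ on the sphere, vanishes on $\mathbb B(x,t-101L)$, and satisfies
$$\mathcal E(f)\le N^{2\eta/3}(H_{t+101L}-H_{t-101L}).$$

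Test the inequality $\mathcal Lv\ge sv$ against $(v-f)_+\mathbf 1_{\mathbb B(x,t)}$. Since $\nabla v\cdot\nabla(v-f)\ge-|\nabla f|^2/4$, we obtain $H_{t-101L}\le\mathcal E(f)/4$. Hence
$$H_{t-101L}\le(1-N^{-2\eta/3})H_{t+101L}.$$
Between the radii $R/2$ and $R$, this can be iterated $cN^\eta$ times. ∎

### 4.2 Lower bound in (1.1)

Take $x=0$, $R=N$, $m=n-\lfloor\eta n\rfloor$ and $s=2^{-zm}$. Let $v(y)$ be the expectation of $e^{-s\tau_N}$ for the diffusion started at $y$. Then $\mathcal Lv=sv$, and $v$ minimizes $H$ among the functions with boundary value $1$. Comparison with the constant $1$ gives $H(\mathbb B(0,N))\le N^C$.

Let $B$ have level $m$. Applied to unit cubes, (1.6) shows that the density of $\nu_B$ is at most $N^{\eta/4}sw/c(B)$. Thus
$$c(B)\int v^2\,d\nu_B\le N^{\eta/4}H(B).$$
Together with (4.1), this proves (4.2).

Lemma 4.1 and (B5) now give $v(0)^2\le N^C\exp(-N^{\eta/4})$. Therefore, for large $n$,
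$$\mathbf P^h\big(\tau_N\le N^{(1-\eta)z}\big)\le e\,v(0)\le1/N.\tag{4.3}$$

### 4.3 Upper bound in (1.1)

Let $g$ be the Green function of $-\nabla\cdot(w\nabla)$ in $\mathbb B(0,N)$ with pole at $0$, extended by zero. Then
$$\mathbf E^h\tau_N=\int gw,\qquad\mathcal E(g\wedge\ell)=\ell\quad(\ell>0).$$
Sobolev's inequality gives $|\{g>\ell\}|\le N^C\ell^{-3}$, hence $\int g^2\le N^C$. With (B5), we get the crude bounds
$$\mathbf E^h\tau_N\le N^C,\qquad g\le N^C\ \text{ outside }\mathbb B(0,1).\tag{4.4}$$

Let $j_1=\lceil\eta n\rceil$ and $R=2^j$, with $j_1\le j\le n-2$. We claim that
$$g(x)\le N^{C\eta}R^{-\zeta}\qquad\text{for }2R\le|x|\le4R.\tag{4.5}$$

Let $B\subset\mathbb B(x,R)$ have level $m=j-\lfloor\eta n\rfloor$. Almost surely $\max_{i\le n}|\Phi_{i,n}(0)|=o(n)$. Combine this with (A2), with (A3) for $K=\lfloor\eta n\rfloor$, and with $\zeta>0$. We find that, almost surely for large $n$, every such $B$ and all its ancestors $A$ satisfy $c(A)\ge N^{-C_3\eta}R^\zeta$.

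Apply (1.7) to $u=g\wedge\ell$ along the ancestral line of $B$. Continue through a bounded number of cubes of level $n$, up to a cube on which $u=0$. With (4.1), this gives
$$\Big(\int(g\wedge\ell)\,d\nu_B\Big)^2\le N^{(C_3+1)\eta}R^{-\zeta}\,\ell.$$
Choose $\ell=4N^{(C_3+1)\eta}R^{-\zeta}$. Then $\nu_B(g>\ell)\le1/2$.

The function $v=(g-\ell)_+$ is a subsolution on $\mathbb B(x,R)$, and it vanishes on a set of $\nu_B$-measure at least $1/2$. So (4.1) implies (4.2) with $s=0$. Also $\mathcal E(v;\mathbb B(x,R))\le\sup_{\mathbb B(x,R)}g\le N^C$. By Lemma 4.1,
$$\mathcal E(v;\mathbb B(x,R/2))\le N^C\exp(-N^{\eta/4}).$$

The density of $\nu_B$ is at most $1$, so $v$ vanishes on a subset of $\mathbb B(x,R/2)$ of volume at least $1/2$. The ordinary Poincaré inequality and (B5) then give $v(x)\le\ell$. This proves (4.5).

By (A2) and (A4), almost surely for large $n$, we have $\int_{\mathbb B(0,4R)}w\le N^\eta R^\psi$ for all the radii $R$ considered. Inside $\mathbb B(0,2^{j_1+1})$, the maximum principle bounds $g$ by the Green function of this ball plus the maximum of $g$ on its boundary. Using (4.4) at the scale $2^{j_1+1}$, together with (4.5), we obtain
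$$\mathbf E^h\tau_N\le N^{C\eta}+N^{C\eta}\sum_{j\le n}2^{(\psi-\zeta)j}\le N^{z+C'\eta}.\tag{4.6}$$

Let $\eta$ tend to zero along a sequence. By (4.3), (4.6), Markov's inequality and the Borel–Cantelli lemma, both $\tau_{2^n}$ and $\mathbf E^h\tau_{2^n}$ equal $2^{(z+o(1))n}$. Monotonicity in $R$ gives the first two limits in (1.1), and inversion gives the third. This completes the proofs of Theorems 1.1 and 1.2. ∎

## A. Basic facts for the field

**(A1)** The field $\Phi_{a,b}$ is stationary, isotropic and centred Gaussian, with variance $(b-a)\log2$. Its value at $x$ depends only on the noise in $\mathbb B(x,2^{b-1})\times[2^a,2^b]$. The field $\Phi_{a+t,b+t}(2^t\cdot)$ has the same law as $\Phi_{a,b}$.

**(A2)** Fix a ball of radius $N^2$. By scaling, Gaussian concentration for suprema and a union bound, w.o.p. on this ball
$$|\Phi_{j-1,j}|+2^j|\nabla\Phi_{j-1,j}|\le n^{2/3}\qquad(1\le j\le n).$$
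The same bound holds for $|\Phi_{a,b}|$, for given $a\ge-2$ and $b\le a+7$. Summing over scales, we get
$$|\Phi_{j,l}(x)-\Phi_{i,l}(y)|\le n^{3/4}\qquad\text{if }i,j\le l\le n,\quad|i-j|\le Cr,\quad|x-y|\le n^C2^j.$$
In the same way, w.o.p. $|h+\Phi_n(0)-\Phi_n|+|\nabla h|\le n^{3/4}$ on $\mathbb B(0,1000N)$.

**(A3)** A union bound over the cubes of level $m$ gives a constant $C_1$ such that, for $k\le K$,
$$P\Big(\sup_{\mathbb B(x,500\cdot2^{m+k})}|\Phi_{m,m+k}|>C_1K\Big)\le2^{-K}.$$

**(A4)** Let $\Sigma$ be the sum of $e^{\gamma\Phi_{m,m+k}}$ over at most $C8^k$ given points, and let $p=\min(1,\sqrt6/\gamma)$. By subadditivity of $t\mapsto t^p$,
$$E\Sigma^p\le C2^{(3+p^2\gamma^2/2)k}=C2^{p\psi k},\qquad\text{so}\qquad P(\Sigma>t2^{\psi k})\le Ct^{-p}.$$
If there are at most $C4^k$ points and $\gamma\ge2$, the choice $p=2/\gamma$ gives the same bound with $2\gamma$ in place of $\psi$.

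## B. Classical results

**(B1) Gaussian isoperimetry** [12]. Suppose that $P(G)\ge\mathcal N(a)$, where $\mathcal N$ is the standard normal distribution function. Then the set $\{W'+\theta:W'\in G,\ \|\theta\|_2\le t\}$ has inner probability at least $\mathcal N(a+t)$.

**(B2) Flows on trees** [14]. Consider a Galton–Watson tree of mean $\mu$, and let $1<\mu'<\mu$. Almost surely on survival, the tree carries a nonzero flow from the root to infinity which is at most $\mu'^{-i}$ at each vertex of generation $i$.

**(B3) Planar duality** [11]. Let $w$ be smooth and positive on a closed square. The left–right conductance for $w$ is the inverse of the top–bottom conductance for $1/w$.

**(B4) Length and energy.** Let $\rho\ge0$ be bounded and Borel, with integral at least $1$ along every rectifiable curve crossing an annulus. Then the conductance of the annulus for a weight $w$ is at most $\int\rho^2w$. This follows by testing with the truncated $\rho$-distance to the inner ball. In integrals along curves, $|\nabla F|$ denotes the pointwise Lipschitz constant of $F$.

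**(B5) Local bound** [10, Theorem 8.17]. Let $v\ge0$ satisfy $\nabla\cdot(w\nabla v)\ge0$ weakly on $\mathbb B(x,t)$, and suppose that $\sup w\le2\inf w$ on this ball. Then $v(x)^2\le Ct^{-3}\int_{\mathbb B(x,t)}v^2$. By (A2), this applies in Section 4 with $t=1/n$.
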